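\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\M{\mathcal M}
\def\ep{\epsilon}
\def\Leb{\mathrm{Leb}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Host's theorem for toral automorphisms]
{Host's equidistribution theorem for hyperbolic toral automorphisms: the exact criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a totally irreducible hyperbolic automorphism of $\T^d$, and let $B$ be a surjective endomorphism which need not commute with $A$. We show that the images under $B^n$ of every $A$-ergodic measure of positive entropy converge to Lebesgue measure if and only if $B$ is ergodic and $B^p+B^{-p}\ne A^l+A^{-l}$ for all $p,l\ge1$. For diagonalizable $B$, the same condition decides whether almost every point of every such measure has an equidistributed $B$-orbit. This extends Host's theorem from expanding maps to automorphisms.
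\end{abstract}

\maketitle

\section{Introduction}

A point whose orbit under one arithmetic map is constrained is expected to behave typically under any unrelated map. The first results of this kind are due to Cassels \cite{Ca} and Schmidt \cite{Sch60}: almost every point of the triadic Cantor set is normal in base $2$. It is now known that only the invariance, the ergodicity and the positive entropy of the Cantor measure matter here.

\begin{thm}[Host \cite{Host95}, Lindenstrauss \cite{Li}, Hochman \& Shmerkin \cite{HS}]\label{tH1}
Let $a,b\ge2$ be multiplicatively independent integers, and let $\nu$ be an ergodic $\times a$-invariant probability measure on $\R/\Z$ with positive entropy. Then $(b^nx)_{n\ge1}$ is equidistributed for $\nu$-almost every $x$.
\end{thm}

A companion question concerns the images of $\nu$ itself. Furstenberg conjectured that, for every non-atomic $\times a$-invariant measure, the images under $\times b^n$ converge to Lebesgue measure; see \cite{Ly,BG}. Johnson \& Rudolph \cite{JR} proved convergence along a set of density one for ergodic measures of positive entropy. Badea \& Grivaux \cite{BG} showed that the conjecture is false without further assumptions, and they also gave counterexamples on tori.

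We study both questions for automorphisms of $\T^d=\R^d/\Z^d$, $d\ge2$. The following terminology will be used. All matrices are non-singular $d\times d$ integer matrices, acting on $\T^d$, and $\Leb$ is Lebesgue measure.
\begin{itemize}
\item $A$ is {\em hyperbolic} if it has no eigenvalue of modulus $1$. It is {\em totally irreducible} if the characteristic polynomial of $A^k$ is irreducible over $\Q$ for every $k\ge1$.
\item $\M(A)$ is the set of ergodic $A$-invariant probability measures with positive entropy.
\item A point $x\in\T^d$ is {\em $B$-normal} if $(B^nx)_{n\ge1}$ is equidistributed with respect to $\Leb$.
\end{itemize}

Points which are normal for one matrix and not for another were constructed by Schmidt \cite{Sch64} and by Brown \& Moran \cite{BM}, for commuting matrices. For general measures of positive entropy, the basic result is the following.

\begin{thm}[Host \cite{Host00}]\label{tH2}
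Assume that all eigenvalues of $A$ have modulus greater than $1$, that $B$ is totally irreducible, and that $\det A$ and $\det B$ are coprime. Then for every $\nu\in\M(A)$, $\nu$-almost every point is $B$-normal.
\end{thm}

The first assumption excludes all automorphisms $A$. For commuting automorphisms, Katok \& Spatzier \cite{KS} and Einsiedler \& Lindenstrauss \cite{EL} proved rigidity theorems for measures of positive entropy which are invariant under {\em both} maps. These theorems do not describe the $B$-orbits of points typical for a measure invariant under $A$ alone. To our knowledge, this problem and the convergence of $B^n_*\nu$ have remained open for automorphisms, even in the commuting case. The answer turns out to be governed by the following condition.

\begin{dfn}\label{d1}
We call $B$ {\em independent of} $A$ if no eigenvalue of $B$ is a root of unity and
$$
B^p+B^{-p}\ne A^l+A^{-l}\quad\text{for all } p,l\ge1.
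$$
\end{dfn}

\begin{thm}\label{t1}
Let $A\in GL_d(\Z)$ be hyperbolic and totally irreducible, and let $B$ be a non-singular integer matrix. The following are equivalent.
\begin{enumerate}
\item[(i)] $B$ is independent of $A$.
\item[(ii)] For every $\nu\in\M(A)$, $B^n_*\nu\to\Leb$ weakly as $n\to\infty$.
\end{enumerate}
If $B$ is diagonalizable over $\mathbb C$, they are also equivalent to
\begin{enumerate}
\item[(iii)] For every $\nu\in\M(A)$, $\nu$-almost every point is $B$-normal.
\end{enumerate}
\end{thm}

No commutation is assumed, and (ii) holds along the full sequence of integers. If $B$ does commute with $A$, then it lies in the field $\Q[A]$, so it is diagonalizable and (i) just says that $A$ and $B$ are multiplicatively independent. In general (i) is a stronger requirement. For hyperbolic $A,B\in SL_2(\Z)$, for instance, it says that their eigenvalues generate different quadratic fields.

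By the variational principle, a closed invariant set of positive topological entropy carries a measure in $\M(A)$. So (ii) has the following consequence.

\begin{cor}\label{c1}
Let $A$ be as in Theorem \ref{t1} and let $B$ be independent of $A$. If $X\subset\T^d$ is closed, $A$-invariant and of positive topological entropy, then $B^nX\to\T^d$ in the Hausdorff metric.
\end{cor}

Statement (ii) comes from a description of the large Fourier coefficients of $\nu$, in which $B$ plays no role. Write frequencies as row vectors, and put $e(y)=e^{2\pi iy}$ and $\widehat\nu(m)=\int e(mx)\,d\nu(x)$. Call a sequence $(m_n)$ in $\Z^d$ {\em $A$-sparse} if there are fixed $w_1,\dots,w_r\in\Q^d$, $r\ge0$, and integers $k_i(n)$ such that
$$
m_n=w_1A^{k_1(n)}+\cdots+w_rA^{k_r(n)}\quad\text{for all } n.
$$

\begin{thm}\label{t2}
Let $A$ be as in Theorem \ref{t1} and let $\nu\in\M(A)$. If $\inf_n|\widehat\nu(m_n)|>0$, then $(m_n)$ has an $A$-sparse subsequence.
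\end{thm}

Host's method uses translations by the finite groups $\ker A^k$, and these groups are trivial for an automorphism. We attach instead a space of functions $E(t)$ to each real linear form $t$ on the unstable space of $A$, and we show by an entropy argument that $E(t)=\{0\}$ unless $t$ is rational (Lemma \ref{lrat}). These spaces are analogous to the eigenspaces of non-singular transformations studied by Host, M\'ela \& Parreau \cite{HMP}. To pass to individual orbits we use martingale differences, as in \cite{HS} and in Hochman's short proof \cite{Ho22} of Theorem \ref{tH1}.

Among other related works, Meiri \& Peres \cite{MP} and Algom \cite{Al} treat diagonal endomorphisms of tori, and Hochman \cite{Ho26} has recently obtained dense orbits on the circle for non-atomic measures of zero entropy.

Section 2 collects notation and standard tools. Section 3 shows that independence is necessary. The rationality lemma is proved in Section 4, and is applied to the measures $B^n_*\nu$ in Section 5 and to typical orbits in Section 6. Section 7 discusses what is left open.

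\section{Preliminaries}

\subsection{Notation}\

From now on $A\in GL_d(\Z)$ is hyperbolic and totally irreducible. Points are column vectors and frequencies are row vectors. We write $|\cdot|$ for the Euclidean norm and the operator norm, and $\|y\|$ for the distance from $y\in\R$ to $\Z$.

Let $\R^d=E^u\oplus E^s$ be the unstable and stable spaces of $A$, and let $\pi$ be the projection onto $E^u$ along $E^s$. It commutes with $A$, and for some $\gamma>0$,
\begin{equation}\label{f1}
|A^{-n}\pi|+|A^n(I-\pi)|\ll e^{-\gamma n}\qquad(n\ge0).
\end{equation}
Define two spaces of row vectors by
$$
V=\{t\in\R^d: t\pi=t\},\qquad V_\Q=\{w\pi: w\in\Q^d\}.
$$
Total irreducibility has the following consequences. The eigenvalues of $A$ are simple, and no quotient of two different ones is a root of unity. Every non-zero rational row or column is a cyclic vector for $A$. In particular, neither $E^u$ nor $E^s$ contains a non-zero rational vector.

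\begin{lem}\label{lliou}
For every non-zero row $z\in\Z^d$, one has $|z\pi|\gg|z|^{1-d}$. In particular, $w\mapsto w\pi$ is injective on $\Q^d$.
\end{lem}
\begin{proof}
The determinant with rows $z,zA,\dots,zA^{d-1}$ is a non-zero integer. It is also a constant multiple of the product of the $d$ coordinates of $z$ in a basis of left eigenvectors of $A$. So each of these coordinates has modulus $\gg|z|^{1-d}$.
\end{proof}

\subsection{Digits and entropy}\

Fix $\nu\in\M(A)$, with entropy $h>0$. Conditional expectations and entropies refer to $\nu$, and $\sigma$-algebras are taken modulo null sets. Choose a translate $\mathcal Q$ of $[0,1)^d$ whose boundary projects to a $\nu$-null set. For $x\in\T^d$ and $k\in\Z$, let $x_k\in\mathcal Q$ represent $A^kx$, and define the {\em digits} of $x$ by
$$
\ep_k=Ax_{k-1}-x_k\in\Z^d.
$$
They form a stationary process with finitely many values. By (\ref{f1}),
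\begin{equation}\label{f2}
\pi x_k=\sum_{j\ge1}A^{-j}\pi\ep_{k+j},\qquad (I-\pi)x_k=-\sum_{j\ge0}A^j(I-\pi)\ep_{k-j}.
\end{equation}
So the digits determine $x$. Put
$$
\A_k=\sigma(\ep_j: j\le k),\qquad \Pi=\bigcap_{k\in\Z}\A_k.
$$
The $\sigma$-algebra $\Pi$ is $A$-invariant, and the Kolmogorov--Sinai theorem gives
\begin{equation}\label{f3}
H(\ep_1,\dots,\ep_n\mid\A_0)=nh,\qquad H(\ep_1,\dots,\ep_n)=nh+o(n).
\end{equation}

We use Fano's inequality in the following averaged form, which follows from the usual one by subadditivity and concavity.

\begin{lem}[Fano's inequality]\label{lfano}
Let $X_1,\dots,X_n$ take at most $L$ values each, let $X_1',\dots,X_n'$ be functions of a random variable $Y$, and let $\rho$ be the average over $j$ of the probabilities that $X_j\ne X_j'$. Then
$$
H(X_1,\dots,X_n\mid Y)\le n\big(-\rho\log\rho-(1-\rho)\log(1-\rho)+\rho\log L\big).
$$
\end{lem}

For $n\ge0$, put
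\begin{equation}\label{f4}
b_n=A^nx_0-x_n=\sum_{j=1}^nA^{n-j}\ep_j\in\Z^d.
\end{equation}

\begin{lem}\label{lent}
$H(b_n)=nh+o(n)$.
\end{lem}
\begin{proof}
By (\ref{f3}) it suffices to show that $H(\ep_1,\dots,\ep_n\mid b_n)=o(n)$. For each value of $b_n$, fix a point $x'$ at which it is taken. Let $b_n(x)=b_n(x')$ and $v=x_0-x_0'$. Both $v$ and $A^nv=x_n-x_n'$ are bounded, so by (\ref{f1}),
$$
|A^jv|\ll e^{-\gamma j}+e^{-\gamma(n-j)}\qquad(0\le j\le n).
$$
If the distance from $x_j$ to $\partial\mathcal Q$ exceeds $|A^jv|$, then $x_j'=x_j-A^jv$. If this holds at both $j-1$ and $j$, then $\ep_j(x)=\ep_j(x')$. As the boundary is null, the average over $1\le j\le n$ of the probabilities that $\ep_j(x)\ne\ep_j(x')$ tends to $0$. Now apply Lemma \ref{lfano}.
\end{proof}

\subsection{A weighted ergodic theorem}\

A bounded sequence $(a_n)$ is a {\em Besicovitch sequence} if, for every $\eta>0$, there is a finite sum $P(n)=\sum_jc_je(n\theta_j)$ with $\limsup_N\frac1N\sum_{n\le N}|a_n-P(n)|<\eta$. The standard example is $a_n=\Psi(g^n)$, where the powers of $g$ are dense in a compact abelian metric group, and $\Psi$ is bounded and continuous almost everywhere for the Haar measure.

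\begin{lem}\label{lerg}
Let $c\ne0$ be real, let $(a_n)$ be a Besicovitch sequence and let $F\in L^\infty(\nu)$. Then $\frac1N\sum_{n\le N}a_nF(A^{\lfloor cn\rfloor}x)$ converges for $\nu$-almost every $x$.
\end{lem}
\begin{proof}
By approximation, we may take $a_n=e(n\theta)$. For $c=\pm1$, the claim is Birkhoff's theorem for the product of $A^{\pm1}$ with a rotation. In general, collect the terms with $\lfloor cn\rfloor=k$. Up to $O(1)$, the sum becomes $\sum_ke(k\theta/c)\Psi(k/c)F(A^kx)$, where $k$ runs between $0$ and $cN$, and
$$
\Psi(y)=\sum_{n\in\Z:\ 0\le c(n-y)<1}e((n-y)\theta).
$$
This function is $1$-periodic and piecewise continuous. So the new weights form a Besicovitch sequence, and the case $c=\pm1$ applies.
\end{proof}

\subsection{Linear recurrences and sums of $S$-units}\

\begin{thm}[Skolem--Mahler--Lech, see \cite{EPSW}]\label{tSML}
Let $\lambda_1,\dots,\lambda_s$ be non-zero complex numbers such that $\lambda_i/\lambda_j$ is not a root of unity for $i\ne j$. If $c_1,\dots,c_s$ are not all zero, then $\sum_ic_i\lambda_i^k=0$ for only finitely many $k\ge0$.
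\end{thm}

Let $K$ be a number field, with absolute values $|\cdot|_v$ normalized to satisfy the product formula. Let $S$ be a finite set of places containing the archimedean ones, and put $\mathcal H(y)=\prod_v\max_i|y_i|_v$ for $y=(y_0:\dots:y_s)\in\mathbb P^s(K)$.

\begin{thm}[Evertse {\cite[Theorem 1]{Ev}}]\label{tEv}
Only finitely many points of $\mathbb P^s(K)$ have $S$-integral coordinates $y_0,\dots,y_s$ such that $y_0+\dots+y_s=0$, no non-empty proper subsum vanishes, and
$$
\prod_{v\in S}\prod_{i=0}^s|y_i|_v\le\mathcal H(y)^{1/2}.
$$
\end{thm}

We write $\mathrm{ht}$ for the absolute logarithmic Weil height. If $\alpha,\beta$ are multiplicatively independent algebraic numbers, then
\begin{equation}\label{f5}
\mathrm{ht}(\beta^n\alpha^{-k})\gg|n|+|k|,
\end{equation}
because the logarithmic embedding maps the $S$-units onto a lattice, with finite kernel.

\section{Necessity part}

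Suppose that $B$ is not independent of $A$. We show that (ii) and (iii) both fail.

First, there are $m\in\Z^d\setminus\{0\}$ and a finite set $W\subset\Q^d$ such that for every $n\ge0$,
\begin{equation}\label{f6}
mB^n=wA^k+w'A^{k'}\quad\text{for some } w,w'\in W,\ k,k'\in\Z.
\end{equation}
Indeed, if $B$ has a root of unity as an eigenvalue, take $m\ne0$ fixed by a power of $B$; then $mB^n$ takes finitely many values. Otherwise $B^p+B^{-p}=A^l+A^{-l}$ for some $p,l\ge1$. Take any $m\ne0$ and $0\le j<p$. The rows $z_n=mB^{j+pn}$ satisfy
$$
z_{n+1}+z_{n-1}=z_n(A^l+A^{-l}).
$$
Since $A^l-A^{-l}$ is invertible, there are $w,w'\in\Q^d$ such that $z_n=wA^{ln}+w'A^{-ln}$ for $n=0,1$, and hence for all $n$. This proves (\ref{f6}).

Let $N$ be a common denominator of the elements of $W$. Fix a non-zero column $b\in\Z^d$, and let $y\in\T^d$ be the class of $\pi b$, which is also the class of $-(I-\pi)b$. By (\ref{f1}), $A^ky\to0$ exponentially as $|k|\to\infty$. Moreover $Ny\ne0$, since $\pi b$ is a non-zero vector of $E^u$. Let $(\omega_k)_{k\in\Z}$ be independent random variables, equal to $1$ with probability $\eta\in(0,1)$ and to $0$ otherwise. Put
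$$
\xi=\sum_{k\in\Z}\omega_kA^ky,
$$
and let $\nu$ be the law of $N\xi$. Then $(A,\nu)$ is a factor of a Bernoulli shift and $\nu$ is not a point mass, so $\nu\in\M(A)$. For an integer row $z$ and any $k$,
$$
\E|1-e(zA^k\xi)|\le\eta\sum_{j\in\Z}|1-e(zA^jy)|.
$$
Choose $\eta$ so small that the right side is at most $1/4$ for all $z\in NW$. By (\ref{f6}),
$$
|1-\widehat\nu(mB^n)|\le1/2\quad\text{for all } n\ge0.
$$
So (ii) fails. So does (iii), since by dominated convergence it would force the Ces\`aro means of $\widehat\nu(mB^n)$ to tend to $0$.

\section{A rationality lemma}

We return to an arbitrary $\nu\in\M(A)$.

\subsection{The spaces $E(t)$}\

For $t\in V$ and $k\in\Z$, put
$$
Z_k(t)=e(tA^{-k}x_k),\qquad E_k(t)=Z_k(t)\cdot L^2(\A_k).
$$
Since $Z_{k-1}(t)=Z_k(t)\,e(tA^{-k}\ep_k)$, one has $E_{k-1}(t)\subset E_k(t)$. Define
$$
E(t)=\bigcap_{k\in\Z}E_k(t).
$$
Let $\zeta_k(t)$ and $\zeta(t)$ be the orthogonal projections of the constant function $1$ onto $E_k(t)$ and $E(t)$, and put $\varphi(t)=|\zeta(t)|$. Thus
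$$
\zeta_k(t)=Z_k(t)\,\E\big[\,\overline{Z_k(t)}\mid\A_k\big],\qquad \zeta_k(t)\to\zeta(t)\ \text{ in } L^2\text{ as } k\to-\infty.
$$
All these functions are bounded by $1$.

\begin{lem}\label{lE}
Let $t,t'\in V$.
\begin{enumerate}
\item[(a)] $E(0)=L^2(\Pi)$, and $e(mx)\in E(m\pi)$ for every $m\in\Z^d$.
\item[(b)] Let $f\in E(t)$, and let $g\in E(t')$ be bounded. Then $fg\in E(t+t')$, $\overline f\in E(-t)$ and $|f|\in E(0)$. Also $f/|f|\in E(t)$, where $0/0=0$.
\item[(c)] If $f\in E(t)$ and $j\in\Z$, then $f\circ A^j\in E(tA^j)$. Moreover, $\zeta_k(t)\circ A^j=\zeta_{k+j}(tA^j)$ and $\zeta(t)\circ A^j=\zeta(tA^j)$.
\item[(d)] If $f\in E(t)$ is bounded, then
$$
\E[f\mid\A_k]=f\,\overline{\zeta_k(t)},\qquad \E[f\mid\Pi]=f\,\overline{\zeta(t)}.
$$
\item[(e)] $\zeta_k(0)=1$, and $\|\zeta_k(t)-\zeta_k(t')\|_{L^\infty}\ll|(t-t')A^{-k}|$ uniformly in $k$.
\end{enumerate}
\end{lem}
\begin{proof}
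For $m\in\Z^d$ the row $mA^{-k}$ is integral, so
$$
e(mx)=e(mA^{-k}x_k)=Z_k(m\pi)\,e\big(mA^{-k}(I-\pi)x_k\big).
$$
The last factor is $\A_k$-measurable by (\ref{f2}), which gives (a). Items (b) and (c) follow from $|Z_k(t)|=1$, $Z_k(t+t')=Z_k(t)Z_k(t')$ and $Z_k(t)\circ A^j=Z_{k+j}(tA^j)$. For (d), write $f=Z_k(t)g$ with $g$ measurable for $\A_k$. Then $\E[f\mid\A_k]=g\,\E[Z_k(t)\mid\A_k]=f\,\overline{\zeta_k(t)}$, and we let $k\to-\infty$. Item (e) holds because $x_k$ is bounded.
\end{proof}

An element of $E(t)$ may vanish on a set of positive measure. This can be repaired by passing to a multiple of $t$.

\begin{lem}\label{lpatch}
Let $f\in E(t)$ and $|f|=1_\Omega$ with $\nu(\Omega)>0$. Then there are $q\in\N$ and $g\in E(qt)$ with $|g|=1$. If $f=1_\Omega$, one can take $g=1$.
\end{lem}
\begin{proof}
The ring $\Z[A]$ is a free abelian group of rank $d$, and $A$ is a unit in it. Let $\Lambda(x)$ be the subgroup generated by $\{A^k: k\in\Z,\ A^kx\in\Omega\}$. By ergodicity, for almost every $x$ there are infinitely many such $k\ge0$. By Theorem \ref{tSML}, a non-zero linear form on $\Q[A]$ vanishes at $A^k$ for only finitely many $k\ge0$. Hence $\Lambda(x)$ has finite index. Since $\Lambda(Ax)=A^{-1}\Lambda(x)$, the index is an invariant function, so it is almost everywhere a constant $q$. Thus $qI\in\Lambda(x)$ for almost every $x$.

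For each finitely supported family of integers $\mathbf n=(n_k)$ with $\sum_kn_kA^k=qI$, put
$$
g_{\mathbf n}=\prod_{k:\ n_k\ne0}(f\circ A^k)^{n_k},
$$
where a negative power means a power of the complex conjugate. By Lemma \ref{lE}, $g_{\mathbf n}\in E(qt)$, and $|g_{\mathbf n}|$ is the indicator of $\Omega_{\mathbf n}=\bigcap_{n_k\ne0}A^{-k}\Omega\in\Pi$. We have just shown that the countably many sets $\Omega_{\mathbf n}$ cover almost every point. Choose disjoint sets $\Omega_{\mathbf n}'\subset\Omega_{\mathbf n}$ in $\Pi$ with the same union, and take $g=\sum_{\mathbf n}g_{\mathbf n}1_{\Omega_{\mathbf n}'}$.
\end{proof}

\subsection{Separation of integer vectors}\

An irrational $t$ distinguishes integer vectors of size $e^{O(n)}$ within $O(n)$ iterations, for infinitely many $n$. We prove this by comparing rational approximations at consecutive scales, as is done for projections of the Sierpi\'nski gasket in \cite{Ho14}.

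\begin{lem}\label{lsep}
Let $t\in V\setminus V_\Q$ and $\kappa>0$. There are $\delta>0$ and $J\in\N$ such that, for infinitely many $n$, every non-zero column $b\in\Z^d$ with $|b|\le e^{\kappa n}$ satisfies
$$
\max_{0\le j<Jn}\|tA^jb\|\ge\delta.
$$
\end{lem}
\begin{proof}
Let $\sum_{i=0}^dp_iX^i$ be the characteristic polynomial of $A$, and put $\delta=1/\sum_i|p_i|$. Fix a large $J$, and suppose that for every large $n$ some $b$ violates the conclusion.

Fix such $n$ and $b$, and let $z_j$ be the integer nearest to $tA^jb$. For $j+d<Jn$, the integer $\sum_ip_iz_{j+i}$ has modulus less than $1$, so it is $0$. Let $M$ be the non-singular integer matrix with columns $b,Ab,\dots,A^{d-1}b$, and put
$$
w_n=(z_0,\dots,z_{d-1})M^{-1}\in\Q^d,\qquad D_n=|\det M|.
$$
Then $D_nw_n\in\Z^d$, and the recurrence gives $z_j=w_nA^jb$ for all $0\le j<Jn$. There is $\kappa_1>0$, independent of $J$, such that $D_n$, $|w_n|$ and $|M^{-1}|$ are at most $e^{\kappa_1n}$ for large $n$.

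The entries of $(t-w_n)A^{Jn-d}M$ have modulus less than $1$. Multiplying on the right by $M^{-1}A^{d-Jn}\pi$ and using (\ref{f1}), we get
\begin{equation}\label{f7}
|t-w_n\pi|\ll e^{(\kappa_1-\gamma J)n}.
\end{equation}
So the integer row $z=D_nD_{n+1}(w_n-w_{n+1})$ satisfies
$$
|z|\ll e^{3\kappa_1n},\qquad |z\pi|\ll e^{(3\kappa_1-\gamma J)n}.
$$
If $\gamma J>3d\kappa_1$, Lemma \ref{lliou} forces $z=0$ for large $n$. Then $w_n$ is eventually constant, and (\ref{f7}) gives $t\in V_\Q$, a contradiction.
\end{proof}

\subsection{The entropy argument}\

\begin{lem}[A rationality lemma]\label{lrat}
If $E(t)\ne\{0\}$, then $t\in V_\Q$.
\end{lem}
\begin{proof}
Suppose that $t\notin V_\Q$. By Lemmas \ref{lE}(b) and \ref{lpatch}, after replacing $t$ by a multiple, we have $e(y)\in E(t)$ for some measurable $y:\T^d\to\R/\Z$. For $j\ge0$, define
$$
c_j=y\circ A^j-tA^jx_0\in\R/\Z.
$$
Since $e(y)\circ A^j\in E_0(tA^j)$, each $c_j$ is $\A_0$-measurable. By (\ref{f4}), the following identities hold modulo $1$:
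\begin{align}
c_j&=(y-tx_0)\circ A^j-tb_j,\label{f8}\\
c_j\circ A^n-c_{n+j}&=tA^jb_n.\label{f9}
\end{align}
We use (\ref{f8}) to show that the $c_j$ carry little entropy, and (\ref{f9}) to show that they determine $b_n$.

Choose $\kappa$ with $2|b_n|\le e^{\kappa n}$ everywhere for all $n\ge1$. Take $\delta$ and $J$ from Lemma \ref{lsep}, and fix an integer $L>2/\delta$. Let $\theta$ be uniformly distributed on $\R/\Z$ and independent of $x$. For $c\in\R/\Z$, put $[c]=\lfloor L\{c+\theta\}\rfloor$, where $\{\cdot\}$ is the fractional part. For fixed $c,c'$, the probability that $[c]\ne[c']$ is at most $L\|c-c'\|$. Let
$$
C_n=([c_0],\dots,[c_{n-1}]).
$$
We claim that
\begin{equation}\label{f10}
H(C_n\mid\theta)=o(n).
\end{equation}

Let $\eta>0$. As the digits determine $x$, there are $R\in\N$ and an $\R/\Z$-valued function $y'$ of $\ep_{-R},\dots,\ep_R$ such that $\int\|y-tx_0-y'\|\,d\nu<\eta/L$. Put $Y=(\ep_{-R},\dots,\ep_{n+R})$. For $0\le j<n$, the variable $c_j'=y'\circ A^j-tb_j$ is a function of $Y$. By (\ref{f8}), $[c_j]\ne[c_j']$ with probability less than $\eta$. So by Lemma \ref{lfano}, $H(C_n\mid Y,\theta)/n$ is arbitrarily small, uniformly in $n$, when $\eta$ is small. On the other hand, $C_n$ is $\A_0$-measurable for each fixed $\theta$. Hence by (\ref{f3}),
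$$
H(C_n\mid\theta)-H(C_n\mid Y,\theta)=H(Y)-H(Y\mid C_n,\theta)\le H(Y)-H(Y\mid\A_0)=o(n).
$$
This proves (\ref{f10}).

Now let $n$ be one of the integers given by Lemma \ref{lsep}, and fix $\theta$. Suppose that $x$ and $x'$ give the same values to $C_{(J+1)n}$ and to $C_{Jn}\circ A^n$. By (\ref{f9}),
$$
\big\|tA^j\big(b_n(x)-b_n(x')\big)\big\|\le2/L<\delta\qquad(0\le j<Jn),
$$
so $b_n(x)=b_n(x')$. Therefore
$$
H(b_n)\le H(C_{(J+1)n}\mid\theta)+H(C_{Jn}\mid\theta)=o(n)
$$
along an infinite sequence of $n$. Since $h>0$, this contradicts Lemma \ref{lent}.
\end{proof}

\begin{cor}\label{cstrict}
If $t\in V\setminus\{0\}$, then $\varphi(t)<1$ almost everywhere.
\end{cor}
\begin{proof}
Suppose that $\Omega=\{\varphi(t)=1\}\in\Pi$ has positive measure, and put $f=1_\Omega\zeta(t)\in E(t)$. By Lemma \ref{lE}(d), $\E[f\mid\Pi]=1_\Omega=|f|$, so $f=1_\Omega$. Then $t\in V_\Q$ by Lemma \ref{lrat}, and $1\in E(qt)$ for some $q\in\N$ by Lemma \ref{lpatch}. Taking powers, we get $1\in E(m\pi)$ for some $m\in\Z^d\setminus\{0\}$.

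By Lemma \ref{lE}(a) and (b), $e(mx)$ is then $\Pi$-measurable, and hence so is $e(mA^kx)$ for every $k$. The group generated by the rows $mA^k$ contains $N\Z^d$ for some $N\in\N$. So $Nx$ is $\Pi$-measurable. As $Nx$ leaves only $N^d$ possibilities for $x$, (\ref{f3}) gives $nh\le d\log N$ for all $n$, which is impossible.
\end{proof}

\section{Convergence part}

In this section we prove Theorem \ref{t2} and the implication (i)$\Rightarrow$(ii).

\subsection{Large Fourier coefficients}\

\begin{lem}\label{lprod}
Fix $\tau\in V$. As $s\to0$ in $V$,
$$
\varphi(\tau+s)\le\varphi(\tau)\varphi(s)+o(1),
$$
where $o(1)$ denotes a function tending to $0$ in $L^1(\nu)$.
\end{lem}
\begin{proof}
Let $f=\zeta(\tau+s)/|\zeta(\tau+s)|\in E(\tau+s)$. By Lemma \ref{lE}(d), for every $k$,
$$
\varphi(\tau+s)=\E[f\mid\Pi]=\E\big[f\,\overline{\zeta_k(\tau+s)}\mid\Pi\big].
$$
Replacing $\zeta_k(\tau+s)$ by $\zeta(\tau)$ changes the right side, in $L^1$, by at most
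$$
O(|sA^{-k}|)+\|\zeta_k(\tau)-\zeta(\tau)\|_{L^1}.
$$
This is arbitrarily small if we first take $-k$ large and then $s$ small. Finally $f\,\overline{\zeta(\tau)}\in E(s)$, so Lemma \ref{lE}(d) gives $\big|\E[f\,\overline{\zeta(\tau)}\mid\Pi]\big|\le\varphi(\tau)\varphi(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $|\widehat\nu(m_n)|\ge\delta>0$ for all $n$, and put $t_n=m_n\pi$. By Lemma \ref{lE}(a) and (d),
\begin{equation}\label{f11}
\delta\le\int\varphi(t_n)\,d\nu.
\end{equation}
Let $\mathcal C=\{t\in V: 1\le|t|\le|A|\}$. Every non-zero $t\in V$ has an iterate $tA^k$ in $\mathcal C$: take the least $k\in\Z$ with $|tA^k|\ge1$. There is $\rho\in(0,1)$ such that
\begin{equation}\label{f12}
\nu\{\varphi(\tau)>\rho\}\le\delta/4\quad\text{for all }\tau\in\mathcal C.
\end{equation}
Otherwise, by compactness, there would be $\tau_j\to\tau$ in $\mathcal C$ with $\nu\{\varphi(\tau_j)>1-1/j\}>\delta/4$. Since $\varphi(\tau_j)\le\varphi(\tau)+o(1)$ by Lemma \ref{lprod}, this would give $\nu\{\varphi(\tau)=1\}\ge\delta/4$, against Corollary \ref{cstrict}.

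Put $t_n^{(0)}=t_n$, and suppose that $t_n^{(r-1)}$ has been defined along a subsequence. If it is $0$ for infinitely many $n$, we stop. Otherwise, passing to a further subsequence, choose integers $k_r(n)$ such that $t_n^{(r-1)}A^{-k_r(n)}$ converges to some $\tau_r\in\mathcal C$, and put
$$
t_n^{(r)}=t_n^{(r-1)}-\tau_rA^{k_r(n)}.
$$
Apply Lemma \ref{lprod} with $s=t_n^{(r)}A^{-k_r(n)}$, and compose with $A^{k_r(n)}$. This gives
$$
\varphi(t_n^{(r-1)})\le\big(\varphi(\tau_r)\circ A^{k_r(n)}\big)\,\varphi(t_n^{(r)})+o(1).
$$
So after $r$ steps, (\ref{f11}) yields
\begin{equation}\label{f13}
\delta\le\liminf_n\int\prod_{i=1}^r\varphi(\tau_i)\circ A^{k_i(n)}\,d\nu.
\end{equation}

Two conclusions follow. First, no $\varphi(\tau_i)$ vanishes identically, so $\tau_i=w_i\pi$ with $w_i\in\Q^d$ by Lemma \ref{lrat}. Second, by (\ref{f12}) and Markov's inequality, at least half of the factors in (\ref{f13}) are at most $\rho$ outside a set of measure $\delta/2$. Hence $\delta\le\delta/2+\rho^{r/2}$, which bounds $r$.

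The procedure therefore stops, and $m_n\pi=\sum_{i\le r}w_iA^{k_i(n)}\pi$ for infinitely many $n$. By Lemma \ref{lliou}, these $m_n$ form an $A$-sparse sequence.
\end{proof}

\subsection{The frequencies $mB^n$}\

\begin{lem}\label{larith}
If $B$ is independent of $A$ and $m\in\Z^d\setminus\{0\}$, then $(mB^n)_{n\ge0}$ has no $A$-sparse subsequence.
\end{lem}
\begin{proof}
Suppose that it has one. Powers of $B$ are also independent of $A$. So, after restricting $n$ to a residue class and changing $m$ and $B$, we may assume that no quotient of two different eigenvalues of $B$ is a root of unity.

Let $\alpha$ be an eigenvalue of $A$, with a column eigenvector $a\in\Q(\alpha)^d$. The map $w\mapsto wa$ is injective on $\Q^d$, as its kernel is a proper $A$-invariant subspace. Write
$$
mB^na=\sum_{j=1}^sP_j(n)\beta_j^n,
$$
where the $\beta_j$ are distinct eigenvalues of $B$, the $P_j$ are non-zero polynomials with algebraic coefficients, and $s\ge1$. By assumption, there are non-zero $w_i\in\Q^d$ such that
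\begin{equation}\label{f14}
\sum_{j=1}^sP_j(n)\beta_j^n-\sum_{i=1}^r(w_ia)\,\alpha^{k_i(n)}=0
\end{equation}
for infinitely many $n$. For large $n$, no term is zero. Choose $K$ and $S$ so that $\alpha$, the $\beta_j$ and the $w_ia$ are $S$-units and the coefficients of the $P_j$ are $S$-integers.

Fix $j$. The term $P_j(n)\beta_j^n$ belongs to a minimal vanishing subsum of (\ref{f14}). We may assume that this subsum has the same set of indices for all $n$ considered. Let $y$ be the vector of its terms. Then $\prod_{v\in S}\prod_i|y_i|_v\le n^{O(1)}$, so Theorem \ref{tEv} gives $\mathcal H(y)\le n^{O(1)}$. Thus the quotient of any two of these terms has height $O(\log n)$. No term $P_{j'}(n)\beta_{j'}^n$ with $j'\ne j$ can occur, because $\mathrm{ht}(\beta_j/\beta_{j'})>0$. So $\mathrm{ht}(\beta_j^n\alpha^{-k_i(n)})=O(\log n)$ for some $i$, and by (\ref{f5}), $\beta_j$ and $\alpha$ are multiplicatively dependent.

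None of these numbers is a root of unity. Hence there are $p\ge1$ and non-zero integers $l_j$ with $\beta_j^p=\alpha^{l_j}$ for all $j$. As $\alpha^{l_1}$ has degree $d$, the characteristic polynomial of $B^p$ is irreducible. It follows that the $P_j$ are constant and that the numbers $\alpha^{l_j}$ are conjugate. Comparing heights, we see that all $|l_j|$ have a common value $l$. Thus $\beta_j^p+\beta_j^{-p}=\alpha^l+\alpha^{-l}$ for every $j$, which gives
$$
mB^{pn}\big(B^p+B^{-p}-A^l-A^{-l}\big)a=0\qquad(n\ge1).
$$
The rows $mB^{pn}$ span $\Q^d$, and $w\mapsto wa$ is injective. So $B^p+B^{-p}=A^l+A^{-l}$, a contradiction.
\end{proof}

If (i) holds, Theorem \ref{t2} and Lemma \ref{larith} show that $\widehat{B^n_*\nu}(m)=\widehat\nu(mB^n)\to0$ for every $m\ne0$. This is (ii).

\section{Equidistribution part}

Assume that $B$ is diagonalizable and independent of $A$. By Weyl's criterion, (iii) will follow once we show that, for each $m\in\Z^d\setminus\{0\}$,
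\begin{equation}\label{f15}
\frac1N\sum_{n\le N}e(mB^nx)\to0\quad\text{for $\nu$-almost every } x.
\end{equation}

\subsection{Splitting the frequencies}\

It is enough to treat each residue class of $n$ to a fixed modulus. So we may replace $B$ by a power, and assume the following for all eigenvalues $\beta\ne\beta'$ of $B$ and $\lambda$ of $A$:
\begin{itemize}
\item[(N1)] $\beta/\beta'$ is not a root of unity;
\item[(N2)] if the {\em slope} $c=\log|\beta|/\log|\lambda|$ is rational, then $c\in\Z$, and $\beta\lambda^{-c}$ is either $1$ or not a root of unity.
\end{itemize}
Here (N2) is imposed on every eigenvalue $\beta$, also when $B$ has only one.

Write $m=\sum_\beta m_\beta$ with $m_\beta B=\beta m_\beta$, and $m_\beta=\sum_\lambda v_{\beta,\lambda}$ with $v_{\beta,\lambda}A=\lambda v_{\beta,\lambda}$. The numbers $\beta$ with $m_\beta\ne0$ form a Galois-stable set of non-zero algebraic integers, and none is a root of unity. By Kronecker's theorem, one of them has modulus greater than $1$. Replacing $A$ by $A^{-1}$ affects neither $\M(A)$, nor independence, nor (N2). So we may assume that $v_{\beta,\lambda}\ne0$ for some pair with $|\beta|>1$ and $|\lambda|>1$.

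Consider all pairs $(\beta,\lambda)$ with $|\lambda|>1$ and $v_{\beta,\lambda}\ne0$. Let $c_1>\dots>c_r$ be their slopes, so that $c_1>0$, and let $I_i$ be the set of pairs of slope $c_i$. Put
$$
t_{i,n}=\sum_{(\beta,\lambda)\in I_i}\beta^nv_{\beta,\lambda},\qquad \tau_{i,n}=t_{i,n}A^{-\lfloor c_in\rfloor},\qquad s_{i,n}=\sum_{j\ge i}t_{j,n}.
$$
These rows lie in $V$, since $I_i$ is stable under complex conjugation. Each sequence $(\tau_{i,n})_n$ is bounded, and
\begin{equation}\label{f16}
s_{1,n}=mB^n\pi,\qquad s_{i,n}A^{-\lfloor c_in\rfloor}-\tau_{i,n}\to0\quad(n\to\infty).
\end{equation}

\begin{lem}\label{ldist}
For each $i$, the sequence $(\tau_{i,n})_n$ is equidistributed for some probability measure $\sigma_i$ on $V$, and $(\psi(\tau_{i,n}))_n$ is a Besicovitch sequence for every continuous $\psi$. If $\sigma_i$ has an atom, then $c_i\in\Z$ and $\beta=\lambda^{c_i}$ for all $(\beta,\lambda)\in I_i$; in this case $\tau_{i,n}$ does not depend on $n$.
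\end{lem}
\begin{proof}
Write $c=c_i$, and define real powers of each $\lambda$ by fixing a logarithm. The numbers $z_{\beta,\lambda}=\beta\lambda^{-c}$, $(\beta,\lambda)\in I_i$, have modulus $1$, and
$$
\tau_{i,n}=\sum_{(\beta,\lambda)\in I_i}z_{\beta,\lambda}^n\,\lambda^{\{cn\}}v_{\beta,\lambda}.
$$
Let $G$ be the closed subgroup generated by $g=(e(c),(z_{\beta,\lambda}))$ in a product of unit circles. Then $\tau_{i,n}=\Psi(g^n)$, where
\begin{equation}\label{f17}
\Psi\big(e(\theta),(y_{\beta,\lambda})\big)=\sum_{(\beta,\lambda)\in I_i}y_{\beta,\lambda}\,\lambda^\theta v_{\beta,\lambda}\qquad(0\le\theta<1).
\end{equation}
If $c\in\Z$, then $\Psi$ is continuous on $G$. If $c$ is irrational, it is continuous outside the null set $\{\theta=0\}$. This proves the first assertion, with $\sigma_i$ the image of the Haar measure of $G$.

Suppose that $\sigma_i$ has an atom. Then $\Psi$ is constant on a subset of positive measure of some connected component $G_0$ of $G$. This component is a coset of a subtorus, and it contains $g^n$ for all $n$ in a progression $n_0+p\Z$. On the universal cover of $G_0$, lift $\theta$ to an affine function which takes values in $[0,1)$ above a part of positive measure of that subset. The right side of (\ref{f17}) becomes a real-analytic function which is constant on a set of positive measure, and hence constant.

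Fix $\lambda$ occurring in $I_i$, and take the coordinate along the corresponding eigenvector. We find that $\lambda^\theta Q$ is constant, where $Q=\sum_\beta a_\beta y_{\beta,\lambda}$ with all $a_\beta\ne0$. By (N1), the numbers $z_{\beta,\lambda}^p$ are distinct. So $Q(g^n)=\sum_\beta a_\beta z_{\beta,\lambda}^n$ does not vanish identically on $n_0+p\Z$.

If $c$ were irrational, $\theta$ would be non-constant. Since $Q$ is bounded, letting $\theta\to-\infty$ would give $\lambda^\theta Q\equiv0$, a contradiction. So $c\in\Z$ by (N2), $\theta=0$, and $Q(g^n)$ is constant on $n_0+p\Z$. This forces $z_{\beta,\lambda}^p=1$ for each $\beta$, and then $z_{\beta,\lambda}=1$ by (N2).
\end{proof}

Call $i$ {\em resonant} if $\sigma_i(V_\Q)>0$. As $V_\Q$ is countable, Lemma \ref{ldist} shows that in this case $c_i\in\Z$ and $t_{i,n}=\tau_iA^{c_in}$ for a fixed $\tau_i\in V_\Q$. If every $i$ were resonant, $(mB^n)$ would be $A$-sparse by Lemma \ref{lliou}, and Lemma \ref{larith} excludes this. Let $i_0$ be the first index which is not resonant. We note that
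\begin{equation}\label{f18}
c_i\ne0\quad\text{for } 1\le i\le i_0.
\end{equation}
This is clear if $i_0=1$. If $i_0>1$, then $B$ shares an eigenvalue with $A^{c_1}$. So the two matrices have the same characteristic polynomial, $B$ is hyperbolic, and no slope is zero.

\subsection{Martingale differences}\

\begin{lem}\label{lmart}
Let $i\le i_0$, and let $f_n\in E(s_{i,n})$ with $|f_n|\le1$. Then for every $R\in\N$, almost everywhere,
$$
\frac1N\sum_{n\le N}\Big(f_n-f_n\cdot\overline{\zeta_{-R}(\tau_{i,n})}\circ A^{\lfloor c_in\rfloor}\Big)\to0.
$$
\end{lem}
\begin{proof}
Put $k_n=\lfloor c_in\rfloor$. By Lemma \ref{lE}(c) and (d), for every $j\in\Z$,
$$
\E[f_n\mid\A_{k_n+j}]=f_n\cdot\overline{\zeta_j(s_{i,n}A^{-k_n})}\circ A^{k_n}.
$$
So Lemma \ref{lE}(e), (\ref{f1}) and (\ref{f16}) give the following estimates in $L^\infty$, for every $T\in\N$:
\begin{align*}
\E[f_n\mid\A_{k_n+T}]&=f_n+O(e^{-\gamma T}),\\
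\E[f_n\mid\A_{k_n-R}]&=f_n\cdot\overline{\zeta_{-R}(\tau_{i,n})}\circ A^{k_n}+o(1)\quad(n\to\infty).
\end{align*}
Let $\Delta_n$ be the difference of the two left sides. Then $|\Delta_n|\le2$, and $\Delta_n$ is orthogonal to $\Delta_{n'}$ when $|k_n-k_{n'}|\ge R+T$. By (\ref{f18}),
$$
\int\Big|\frac1N\sum_{n\le N}\Delta_n\Big|^2d\nu=O(1/N).
$$
Hence these averages tend to $0$ almost everywhere along the squares, and then along all $N$ by boundedness. It remains to let $T\to\infty$.
\end{proof}

We now prove (\ref{f15}). Start from $f_{1,n}=e(mB^nx)$, which lies in $E(s_{1,n})$. There are two kinds of steps.\smallskip

(1). {\em Removing a resonant term.} This step is in the spirit of the reduction to the Pinsker factor by Derrien \& Lesigne \cite{DL}. Let $i<i_0$, and suppose that $f_{i,n}\in E(s_{i,n})$ with $|f_{i,n}|\le1$ have been defined. Put
$$
f_{i+1,n}=f_{i,n}\cdot\overline{\zeta(\tau_i)}\circ A^{c_in}.
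$$
By Lemma \ref{lE}(b) and (c), $f_{i+1,n}\in E(s_{i+1,n})$, and $|f_{i+1,n}|\le1$. By Lemma \ref{lmart}, for every $R$, almost everywhere,
$$
\limsup_{N\to\infty}\Big|\frac1N\sum_{n\le N}(f_{i,n}-f_{i+1,n})\Big|\le\lim_{N\to\infty}\frac1N\sum_{n\le N}|\zeta_{-R}(\tau_i)-\zeta(\tau_i)|\circ A^{c_in}.
$$
By Birkhoff's theorem, the limit on the right exists and has integral $\|\zeta_{-R}(\tau_i)-\zeta(\tau_i)\|_{L^1}$. This tends to $0$ as $R\to\infty$, so the left side vanishes almost everywhere.\smallskip

(2). {\em The first non-resonant term.} Let $i=i_0$. By Lemma \ref{lmart}, for every $R$, almost everywhere,
\begin{equation}\label{f19}
\limsup_{N\to\infty}\Big|\frac1N\sum_{n\le N}f_{i,n}\Big|\le\Theta_R:=\lim_{N\to\infty}\frac1N\sum_{n\le N}|\zeta_{-R}(\tau_{i,n})|\circ A^{\lfloor c_in\rfloor}.
\end{equation}
The limit on the right exists almost everywhere. Indeed, $\tau\mapsto|\zeta_{-R}(\tau)|$ is continuous from $V$ to $L^\infty(\nu)$. Using a partition of unity, we can approximate it uniformly on a bounded set by finite sums $\sum_j\psi_j(\tau)F_j$, with $\psi_j$ continuous and $F_j\in L^\infty(\nu)$. Lemmas \ref{ldist} and \ref{lerg} apply to each term.

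By dominated convergence,
$$
\int\Theta_R\,d\nu=\int\|\zeta_{-R}(\tau)\|_{L^1}\,d\sigma_i(\tau)\longrightarrow\int\|\zeta(\tau)\|_{L^1}\,d\sigma_i(\tau)\quad(R\to\infty).
$$
The last integral is $0$, because $\sigma_i(V_\Q)=0$ and $\zeta(\tau)=0$ outside $V_\Q$ by Lemma \ref{lrat}. So the left side of (\ref{f19}) vanishes almost everywhere.\smallskip

Combining (1) for $i=1,\dots,i_0-1$ with (2), we obtain (\ref{f15}). The proof of Theorem \ref{t1} is complete.

\section{Further remarks on Host's theorem}

Theorem \ref{t1} contains a rigidity statement. Let $B$ be independent of $A$, and let $\mu$ be a probability measure invariant under both maps. Let $\mu_+$ be the part of $\mu$ formed by its $A$-ergodic components of positive entropy, and let $a$ be its mass. By (ii) and dominated convergence,
$$
\mu=B^n_*\mu\ge B^n_*\mu_+\to a\,\Leb.
$$
So $\mu\ge a\,\Leb$, and therefore $\mu_+=a\,\Leb$. For commuting automorphisms this is known from \cite{EL}.

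Our argument leaves the following questions open.
\begin{itemize}
\item Does (i) imply (iii) when $B$ is not diagonalizable? Jordan blocks add a logarithmic term to the times $\lfloor c_in\rfloor$, and Lemma \ref{lerg} no longer applies.
\item Does Theorem \ref{t1} hold for totally irreducible $A$ with eigenvalues of modulus $1$? We used hyperbolicity to recover a point from its digits and to construct the measure in Section 3. In Section 6 it also ensures that the growth of $mB^n$ is visible on the unstable space of $A$ or of $A^{-1}$.
\item For which measures is there a rate of convergence in (ii)? The proof of Theorem \ref{t2} relies on compactness and gives none.
\end{itemize}

\end{document}
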